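\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\perf}{\Sigma^{\mathrm{perf}}}

\begin{document}

\title{Which Period Maps Admit a Polyhedral Fan?}
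\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract}
\end{center}
{\footnotesize
Kato and Usui extend a period map to the boundary provided that its monodromy cones fit into a fan stable under a discrete group $\Gamma$. For arithmetic $\Gamma$ we give a necessary and sufficient condition for such a fan to exist, valid for every Mumford--Tate domain and any number of parameters. We also construct one canonical fan which, after subdivision, serves every period map that has a fan at all.

A converse to the theorem of Ash--Mumford--Rapoport--Tai follows: for an absolutely simple group, a period map of rank at least two with a Hodge--Tate degeneration has a fan only in the classical cases. For Hodge numbers $(1,2,2,1)$ we treat every Zariski dense $\Gamma$, and find that thin groups always admit a fan. The Hosono--Takagi family has arithmetic monodromy and admits none.
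\tableofcontents
}

\section{Introduction}

If $D$ is a Hermitian symmetric domain and $\Gamma$ is arithmetic, reduction theory supplies $\Gamma$-stable polyhedral decompositions of the cones attached to the cusps, and these give the toroidal compactifications of $\Gamma\backslash D$ \cite{AMRT10}. Kato and Usui \cite{KU08} carried the second step over to arbitrary period domains. To a $\Gamma$-stable fan $\Sigma$ of nilpotent cones they attach a space $\Gamma\backslash D_\Sigma$ of nilpotent orbits, and a period map extends to this space when $\Sigma$ accommodates its monodromy cones. The first step, finding $\Sigma$, was left as a conjecture: there should be a \emph{complete} fan, good for all period maps at once.

Watanabe \cite{Wat08} disproved the conjecture. Deng \cite{Den21} gave further counterexamples and proposed to look instead for a fan adapted to one given period map, taking as a test case the Calabi--Yau family of Hosono and Takagi \cite{HT14,HT18}. Chen \cite{Che23} studied a second family, and Hayama \cite{Hay13} had earlier obtained fans of a special type from those of Siegel space. Later work relaxed the requirements. The \emph{weak} fans of Kato--Nakayama--Usui \cite{KNU13} exist for all two-parameter period maps \cite{DR23}, and a variant of them exists for Calabi--Yau threefolds with degenerations of types I and IV \cite{Den23}. The image of any period map can be completed without enlarging $\Gamma\backslash D$ \cite{BFMT25,DT25,LS26}. None of these results says which period maps the original construction of Kato and Usui applies to.

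\medskip

This paper answers that question for arithmetic groups. Let $\g=\bigoplus\g_j$ be the decomposition into $\Q$-simple ideals of the Lie algebra acting on $D$, and let $K_j$ be the number field over which $\g_j$ is absolutely simple. A subscript $j$ denotes projection to $\g_j$. After the preparations of Sections \ref{S2} and \ref{S3}, we prove in Sections \ref{S4} and \ref{S5} the following (\textbf{Theorem \ref{thmA}}).\\

\noindent\textbf{Main Result 1: }\textit{Let $\Gamma$ be arithmetic. A period map admits a $\Gamma$-fan if and only if each monodromy cone $\sigma$ has a rational interior point $N$ such that, for every $j$, either the Killing form is positive semidefinite on $[N_j,\g_{j,\R}]$, or $\sigma_j\subset (K_j\otimes\R)N_j$. In that case the fan can be taken inside a subdivision of a fan $\perf$ which does not depend on the period map.}\\

The obstruction comes from centralizers: an element of $\Gamma$ fixing an interior point of a cone of a fan preserves that cone. Kato, Nakayama and Usui used this observation in examples with mixed Hodge structures \cite[\S7.2]{KNU13}, and Deng compared the centralizers of a cone and of its interior points in his study of complete fans. Our contribution is to show that it is the only obstruction, and that its vanishing forces a Euclidean Jordan algebra to appear, with the kind of cone to which the classical reduction theory applies.

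In Section \ref{S6} we deduce that a single Hodge--Tate degeneration is enough to confine fans to the classical setting (\textbf{Theorem \ref{thmB}}).\\

\noindent\textbf{Main Result 2: }\textit{Let $\g$ be absolutely simple and $\Gamma$ arithmetic. A period map of rank at least two with a Hodge--Tate degeneration admits a $\Gamma$-fan if and only if $D$ is classical, that is, every tangent vector of $D$ is horizontal.}\\

Monodromy groups need not be arithmetic. In Section \ref{S7} we remove this hypothesis for the Hodge numbers considered by Deng and Chen (\textbf{Theorem \ref{thmC}}).\\

\noindent\textbf{Main Result 3: }\textit{Consider a period map of type $(1,2,2,1)$ and a Zariski dense group $\Gamma\leq Sp(H_\Z,Q)$ containing its monodromy. A $\Gamma$-fan exists if and only if $\Gamma$ has infinite index, or all monodromy cones of dimension at least two are of type $\mathrm{I}$.}\\

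In the Appendix we show that the Hosono--Takagi family admits no fan, either for its own monodromy group or for any arithmetic group. Thus \cite[Thm.~5.3]{Den21}, as stated in the October 2021 version, is not correct. The completion sought there does exist if one uses a weak fan, by \cite{DR23}.

Our results concern fans in the original sense. We do not decide the existence of weak fans in three or more parameters, and we treat thin groups only in type $(1,2,2,1)$.

\section{Preliminaries}\label{S2}

Fix a polarized Hodge structure $(H_\Z,Q,F_0^\bullet)$ and a connected semisimple $\Q$-group $G\leq Aut(H_\Q,Q)$ whose Lie algebra $\g$ is a Hodge substructure of $End(H_\Q)$. Put $D=G(\R)^+F_0^\bullet$ and $G_\Z=G(\Q)\cap Aut(H_\Z)$. This covers connected period domains and Mumford--Tate domains. We call $\Gamma\leq G_\Z$ \textbf{arithmetic} if it has finite index.

Let $\kappa$ be the Killing form. The Weil operator is an inner Cartan involution of $\g_\R$. Hence $-\kappa$ polarizes $\g$, the simple ideals of $\g_\R$ are absolutely simple, and the fields $K_j$ are totally real.

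Throughout, $B$ is a smooth connected quasi-projective variety and
\begin{equation}
\varphi:B\to\Gamma_0\backslash D
\end{equation}
is the period map of a polarized integral variation of Hodge structure with monodromy group $\Gamma_0\leq G_\Z$. After a finite \'etale cover every such variation has this form, with $G$ its connected algebraic monodromy group \cite{And92}. The \textbf{rank} of $\varphi$ is the generic rank of its differential.

A \textbf{compactification} $\bar B$ is always smooth and projective, with simple normal crossing boundary. At a point of $\bar B$, a local lift of $\varphi$ determines the logarithms $N_i\in\g$ of the unipotent parts of the local monodromies, and a limit filtration $F^\bullet$. We call $\sigma=\sum\R_{\geq0}N_i$ a \textbf{monodromy cone}, and $(\sigma,F^\bullet)$ generates a nilpotent orbit \cite{Sch73}. The monodromy cones form finitely many $\Gamma_0$-orbits, and their faces are again monodromy cones. We write $\sigma^\circ$ for the relative interior and $\sigma_\Q$ for the rational span. All points of $\sigma^\circ$ have the same weight filtration $W_\bullet$ \cite[Thm.~3.3]{CK82}.

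Let $(N,Y,N^+)$ be an $\mathfrak{sl}_2$-triple in $\g_\R$, with $[Y,N]=-2N$ and $[N^+,N]=Y$. Let $\g(k)\subset\g_\R$ be the $k$-eigenspace of $\ad Y$. Set
\begin{equation}
\fr=\g(0)\cap\ker\ad N,\quad J=\g(-2)\cap\ker\ad N,\quad
\fu=\bigoplus_{k<0}\g(k)\cap\ker\ad N.
\end{equation}
The centralizer of $N$ has Lie algebra $\fr\oplus\fu$, where $\fr$ is reductive and $\fu$ is the Lie algebra of the unipotent radical. For $M,M'\in J$ put
\begin{equation}
A_M=[N^+,M],\qquad b(M,M')=\kappa(A_M,A_{M'}).
\end{equation}

We use the following form of the results of Schmid and Cattani--Kaplan--Schmid. It is obtained by passing to the $\R$-split limiting mixed Hodge structure on $\g$.

\begin{theorem}[\cite{Sch73,CKS86}]\label{thmHR}
Let $(\sigma,F^\bullet)$ generate a nilpotent orbit and let $N\in\sigma^\circ$. There is a Lie algebra bigrading $\g_\CC=\bigoplus\g^{p,q}$ with $\overline{\g^{p,q}}=\g^{q,p}$ and $\sigma\subset\g^{-1,-1}$, and a real triple $(N,Y,N^+)$ with $N^+\in\g^{1,1}$ and $\ad Y=p+q$ on $\g^{p,q}$. If $\epsilon$ is the involution of $\bigoplus_k\g(2k)$ equal to $i^{p-q}$ on $\g^{p,q}$, then
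\[
\kappa(x,\epsilon x)<0\quad(0\neq x\in\fr),\qquad b(x,\epsilon x)>0\quad(0\neq x\in J).
\]
\end{theorem}

The inequalities are the Hodge--Riemann relations on the primitive parts of weights $0$ and $2$. We write $\fr^-$ and $J^-$ for the $(-1)$-eigenspaces of $\epsilon$. All these structures decompose along the simple ideals of $\g_\R$.

\section{Fans attached to a period map}\label{S3}

A \textbf{fan} is a set of sharp rational polyhedral cones in $\g_\R$, each consisting of commuting nilpotent elements, which is closed under taking faces and in which any two cones meet along a common face. Given closure under faces, the last condition says that distinct cones have disjoint relative interiors. A fan is \textbf{strongly compatible} with $\Gamma$ if it is $\Ad(\Gamma)$-stable and each cone is generated by logarithms of elements of $\Gamma$.

\begin{definition}\label{deffan}
Let $\Gamma_0\leq\Gamma\leq G_\Z$. A \textbf{$\Gamma$-fan for $\varphi$} is a fan $\Sigma$, strongly compatible with $\Gamma$, for which some compactification of $B$ has the following property. For each of its limits $(\sigma,F^\bullet)$, the cone $\sigma$ lies in a cone of $\Sigma$, and if $\tau$ is the smallest such cone, then $(\tau,F^\bullet)$ generates a nilpotent orbit.
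\end{definition}

For neat $\Gamma$ this is the condition under which $\varphi$ extends to a morphism of logarithmic manifolds $\bar B\to\Gamma\backslash D_\Sigma$. See \cite[Thms.~A, B]{KU08}, and \cite{KP16} for Mumford--Tate domains. We do not assume that $\Sigma$ has finitely many $\Gamma$-orbits. The next lemma lets us work on a fixed compactification $\bar B$.

\begin{lemma}\label{lemcover}
\begin{description}
\item[(i).] Let $B'\to B$ be a connected finite \'etale cover and $\Sigma$ a $\Gamma'$-fan for the period map of $B'$. Then each monodromy cone of $\bar B$ is covered by finitely many cones of $\Sigma$.
\item[(ii).] Let $\Sigma$ be a $\Gamma$-stable fan in which each monodromy cone of $\bar B$ is a finite union of cones. Then the cones of $\Sigma$ contained in $\Gamma$-translates of monodromy cones form a $\Gamma$-fan for $\varphi$.
\end{description}
\end{lemma}

\begin{proof}
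Consider a morphism of compactifications extending a finite \'etale cover. Boundary equations pull back to monomials times units. So if $(\sigma',F'^\bullet)$ is a limit lying over $(\sigma,F^\bullet)$, then
\begin{equation}\label{eqpull}
\sigma'^\circ\subset\sigma^\circ,\qquad F'^\bullet\in\exp(\sigma_\CC)F^\bullet.
\end{equation}

(i) Take a compactification $\bar B''$ of $B'$ mapping both to $\bar B$ and to the compactification in Definition \ref{deffan}. Each of its monodromy cones lies in a cone of $\Sigma$. Let $\sigma$ arise at the center $x$ of a polydisc $U\subset\bar B$. The lift defining $\sigma$ selects a component $U'\subset B'$ of the preimage of $U\cap B$. The points of the closure of $U'$ over $x$ form a compact set, which we cover by finitely many coordinate polydiscs mapping into $U$. Since $\pi_1(U')$ fixes $\sigma$ pointwise, these give finitely many monodromy cones $\sigma'_k\subset\sigma$.

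For sufficiently divisible positive integers $a_i$, the arc $t\mapsto(t^{a_1},\dots,t^{a_r},0)$ in $U$ lifts to $U'$ and extends to $\bar B''$. Hence $\sum a_iN_i$ lies in some $\sigma'_k$. Taking closures gives $\sigma=\bigcup\sigma'_k$.

(ii) Every rational point of a monodromy cone has a positive multiple in $\log\Gamma_0$, which gives strong compatibility. Pull $\Sigma$ back by the maps $(a_i)\mapsto\sum a_iN_i$. As $\Sigma$ is $\Gamma_0$-stable, this defines a finite rational subdivision of the cone complex of $\bar B$. A regular projective refinement \cite{KKMS73} gives a compactification on which each monodromy cone $\sigma'$ lies in a cone of $\Sigma$. The smallest such cone $\tau$ satisfies $\sigma'\subset\tau\subset\sigma$. By \eqref{eqpull} it meets $\sigma^\circ$, so $(\tau,F'^\bullet)$ generates a nilpotent orbit.
\end{proof}

\section{Centralizers of nilpotent cones}\label{S4}

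Fix a real triple $(N,Y,N^+)$. For $M,M'\in J$ define
\begin{equation}
M^+=-\tfrac12[N^+,A_M],\qquad M\circ M'=-\tfrac12[A_M,M'].
\end{equation}
This product goes back to Tits \cite{Tit62}. For Jordan algebras attached to Lefschetz operators, compare \cite{LL97}.

\begin{lemma}\label{lemprod}
Let $M,M',M''\in J$ commute with one another.
\begin{description}
\item[(i).] $M\circ M'=M'\circ M\in J$, and $N\circ M=M$.
\item[(ii).] $b(M\circ M',M'')=b(M',M\circ M'')$.
\item[(iii).] Suppose $e\in J\setminus\{0,N\}$ satisfies $e\circ e=e$, and put $f=N-e$. Then $(e,A_e,e^+)$ and $(f,A_f,f^+)$ are commuting $\mathfrak{sl}_2$-triples with sum $(N,Y,N^+)$.
\end{description}
\end{lemma}

\begin{proof}
We have $[A_M,M']-[A_{M'},M]=[N^+,[M,M']]=0$. Also $[N,A_M]=2M$, so $[N,[A_M,M']]=0$. Together with $A_N=Y$ this gives (i).

The assignment $(N,Y,N^+)\mapsto(M,A_M,M^+)$ is a map of $\mathfrak{sl}_2$-modules. So the Weyl element $w$ of the triple acts by $M\mapsto-M^+$, $A_M\mapsto-A_M$, $M^+\mapsto-M$. Applying $w$ and using the invariance of $\kappa$,
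\[
\kappa([A_M,M'],M''^+)=-\kappa([A_M,M'^+],M'')=\kappa(M'^+,[A_M,M'']).
\]
Since $b(x,y)=2\kappa(x,y^+)$, this is (ii).

In (iii) we have $e\circ f=0$ and $f\circ f=f$. Thus $[A_e,e]=-2e$ and $[A_e,f]=0$, and applying $w$ gives $[A_e,e^+]=2e^+$ and $[A_e,f^+]=0$. In the identity $A_e=[e^+,e]+[f^+,e]$, the last term has $A_e$-weight $-2$ and the others have weight $0$. Hence $[f^+,e]=0$ and $[e^+,e]=A_e$. The same holds with $e$ and $f$ exchanged. Finally $[e,f]=0$, and so $[e^+,f^+]=0$.
\end{proof}

\begin{definition}
A nilpotent element $N\in\g_\R$ is \textbf{classical} if $\kappa$ is positive semidefinite on $[N,\g_\R]$. A rational cone $\sigma$ underlying a nilpotent orbit is \textbf{Euclidean} if it has a rational interior point $N$ such that, for every $j$, either $N_j$ is classical or $\sigma_j\subset(K_j\otimes\R)N_j$.
\end{definition}

\begin{lemma}\label{lemclassical}
$N$ is classical if and only if $\g(k)=0$ for $|k|\geq3$ and $b$ is positive definite on $J=\g(-2)$.
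\end{lemma}

\begin{proof}
The form $\kappa([N,x],[N,y])=-\kappa((\ad N)^2x,y)$ pairs $\g(k)$ with $\g(4-k)$. For $k\geq3$ the space $\g(k)$ is isotropic, and it meets the radical trivially because $(\ad N)^2$ is injective on it. So semidefiniteness forces these spaces to vanish. When they do, the form lives on $\g(2)$, where $[N,M^+]=-A_M$ identifies it with $b$.
\end{proof}

The following is the main step of the paper.

\begin{theorem}\label{thmcent}
Let $\sigma$ be a rational cone underlying a nilpotent orbit, let $N\in\sigma^\circ$ be rational, and let $\Gamma$ be arithmetic. If a finite-index subgroup of the centralizer $Z_\Gamma(N)$ fixes $\sigma$ pointwise, then $\sigma$ is Euclidean.
\end{theorem}

\begin{proof}
We use the triple and bigrading of \textbf{Theorem \ref{thmHR}}. We also need a standard consequence of the Poincar\'e--Birkhoff--Witt theorem:
\begin{description}
\item[($*$)] If $T$ is a semisimple element with real eigenvalues in a complex simple Lie algebra, then the eigenspace of $\ad T$ for the largest (or smallest) eigenvalue is irreducible under the centralizer of $T$.
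\end{description}

\emph{Step 1: $\sigma$ commutes with $\fu$ and $\fr^-$.}
The Zariski closure of an arithmetic subgroup of $Z_G(N)$ contains the unipotent radical. By Borel's density theorem \cite{Bor66}, its image in the reductive quotient contains every $\Q$-simple factor of the derived group with noncompact real points. So $\sigma$ commutes with $\fu$ and with each noncompact simple ideal of $\fr$.

The derivation acting by $i(p-q)$ on $\g^{p,q}$ is $\ad E$ for some $E\in\fr$. Hence $\fr^-\subset[E,\fr]\subset[\fr,\fr]$, and $\epsilon=\exp(\frac\pi2\ad E)$ preserves every ideal of $\fr$. The form $\kappa$ is positive on $\fr^-$ and negative on compact simple ideals. Therefore $\fr^-$ lies in the sum of the noncompact ones.

\medskip

In Steps 2--4 we fix a simple ideal $\fs\subset\g_\R$ in which the projection of $\sigma$ has dimension at least two, and we replace all objects by their components in $\fs$. We show that $N$ is then classical.

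\emph{Step 2: an idempotent.}
Let $\fc$ be the space of real elements of $\fs^{-1,-1}$ commuting with $\fu$ and $\fr^-$. It contains $\sigma$, so $\dim\fc\geq2$. As $N\in\fu$, we have $\fc\subset J\subset\fu$, and $\fc$ is abelian. For $M\in\fc$, the element $A_M$ has type $(0,0)$ and commutes with $\fr^-$. It normalizes $\fu$, because $[N,[A_M,x]]=2[M,x]=0$ for $x\in\fu$. Thus $\fc$ is closed under $\circ$.

The form $b$ is positive definite on $\fc$. Let $x$ maximize $b(x\circ x,x)$ on the unit sphere, with maximum $\lambda>0$. By \textbf{Lemma \ref{lemprod}}, the first and second derivative tests give
\[
x\circ x=\lambda x,\qquad 2b(x\circ y,y)\leq\lambda\quad\text{for unit vectors }y\perp x.
\]
So $e=x/\lambda\in\fc$ is a nonzero idempotent, and the inequality shows $e\neq N$. Put $f=N-e$, and let $\fs_{k,l}\subset\fs_\CC$ be the joint eigenspaces of $(\ad A_e,\ad A_f)$.

\emph{Step 3: the weights of $Y$ lie in $[-2,2]$.}
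Under the two commuting triples, $\fs_\CC$ is a sum of modules $V_k\boxtimes V_l$, where $V_k$ has highest weight $k$. If $k,l\geq1$, such a summand contains a nonzero vector of $Y$-weight $2-k-l$ killed by $N$. This vector is not killed by $e$, since the joint kernel of $e$ and $f$ is the line of weight $-k-l$. As $[e,\fu]=0$, we must have $k=l=1$. So every joint weight has the form
\begin{equation}\label{eqweights}
(k,0),\qquad(0,l),\qquad\text{or}\qquad(\pm1,\pm1).
\end{equation}
Let $m,n\geq2$ be the largest eigenvalues of $\ad A_e$ and $\ad A_f$, and suppose $m\geq3$. Then $1/m+1/n<1$, so the top eigenspace of $T=A_e/m+A_f/n$ is $\fs_{m,0}\oplus\fs_{0,n}$, with both summands nonzero. The centralizer of $T$ involves at most the weights $(0,0)$ and $\pm(1,-1)$. Neither $(m+1,-1)$ nor $(m-1,1)$ occurs in \eqref{eqweights}, so the centralizer preserves $\fs_{m,0}$. This contradicts ($*$). Hence $m=2$, and likewise $n=2$. In particular $J=\fs(-2)$ is abelian.

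\emph{Step 4: $J^-=0$.}
Let $x\in J^-$ and $\delta=[A_e,A_x]$. Then $\epsilon\delta=-\delta$ and $[\delta,N]=4(e\circ x-x\circ e)=0$, so $\delta\in\fr^-$. Consequently $[\delta,e]=0$, which says
\[
e\circ(e\circ x)=e\circ x.
\]
Multiplication by $e$ is $\frac12$ on $\fs_{-1,-1}$, so $x$ has no component there. Since $\epsilon$ fixes both triples, it is the identity on $\fs_{-1,-1}$, and hence on $\fm=\bigoplus\fs_{\pm1,\pm1}$, the isotypic component of $V_1\boxtimes V_1$.

Within the subalgebra $\bigoplus_k\fs(2k)_\CC$, the space $\fm$ is the part of odd $A_e$-weight. So $I=\fm+[\fm,\fm]$ is an ideal of this subalgebra, and $\epsilon=1$ on $I$. By ($*$), $J_\CC$ is irreducible under $\fs(0)_\CC$. If $\fm$ were zero, $\fs(0)_\CC=\fs_{0,0}$ would preserve $\fs_{-2,0}$, which contains $e$ but not $f$. Thus $\fm\neq0$, so $I\cap J_\CC\neq0$ and $J_\CC\subset I$. Hence $J^-=0$. By \textbf{Theorem \ref{thmHR}} and \textbf{Lemma \ref{lemclassical}}, $N$ is classical.

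\emph{Step 5: rational factors.}
Return to $\g$, and suppose $\sigma_j\not\subset(K_j\otimes\R)N_j$. Then $N_j\neq0$, because $\sigma_j\subset W_{-2}\g_{j,\R}$. Some rational point of $\sigma_j$ is therefore independent of $N_j$ over $K_j$. The two remain independent under every real embedding of $K_j$. So Steps 2--4 apply to every simple ideal of $\g_{j,\R}$, and $N_j$ is classical.
\end{proof}

\section{A universal fan}\label{S5}

We attach an open cone $C(N)$ in a rational subspace $U(N)\subset\g_{j,\R}$ to every rational nilpotent $N\in\g_j$, with $C(0)=\{0\}$.

\begin{description}
\item[(I).] If $N$ is not classical, $U(N)=(K_j\otimes\R)N$, and $C(N)$ consists of the totally positive multiples of $N$.
\item[(II).] If $N$ is classical, $U(N)$ is the image of $(\ad N)^2$. For a rational triple this is $\g(-2)$, and $\circ$ makes it a Jordan algebra with unit $N$, defined over $\Q$ \cite{Tit62}. It is Euclidean by \textbf{Lemmas \ref{lemprod}} and \textbf{\ref{lemclassical}}. Let $C(N)$ be its symmetric cone, the component of $N$ in the set of invertible elements \cite[Chap.~III]{FK94}.
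\end{description}

In case (II), $(\ad M)^2:\Gr^W_2\g_\R\to U(N)$ is the quadratic representation of $M$ composed with a fixed isomorphism. So $M$ is invertible exactly when this map is bijective, and $C(N)$ does not depend on the triple. The definition in (II) also makes sense for real $N$.

In both cases $C(N)$ is the cone of a Euclidean Jordan algebra defined over $\Q$. Let $C^*(N)$ be the convex hull of the rational points of its closure, and put $L_j=\g_j\cap End(H_\Z)$. We recall the perfect cone decomposition.

\begin{theorem}[{\cite[Chap.~II, \S\S4--5]{AMRT10}; see also \cite{Loo14}}]\label{thmAMRT}
The cones over the bounded faces of the convex hull of $(C^*(N)\cap L_j)\setminus\{0\}$, together with $\{0\}$, form a fan $\Sigma(N)$ with support $C^*(N)$. Every rational polyhedral cone in $C^*(N)$ is covered by finitely many of them.
\end{theorem}

\begin{prop}
The products $\prod_j\tau_j$, where $\tau_j\in\Sigma(N_j)$ for some rational nilpotent $N_j\in\g_j$, form a $G_\Z$-stable fan $\perf$.
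\end{prop}

\begin{proof}
We may work in one factor. We claim that for rational $M\in C^*(N)$, the cone $C(M)$ is the relative interior of a face of $\overline{C(N)}$. In case (I), either $M=0$ or $C(M)=C(N)$.

In case (II), the spectral theorem writes $M=\Ad(\exp A_X)e$, with $X\in U(N)$ and $e$ a real idempotent. The automorphism $\Ad(\exp A_X)$ preserves $C(N)$, so we may replace $M$ by $e$, and we may assume $e\neq0,N$. For the triples of \textbf{Lemma \ref{lemprod}(iii)}, only modules $V_k\boxtimes V_l$ with $k+l\leq2$ occur. Hence $\ad A_e$ has eigenvalues in $[-2,2]$, and its $(-2)$-eigenspace is the Peirce space $\{x\in U(N):e\circ x=x\}$. This space is killed by $f^+$, so $e$ and $N$ define the same product and the same form $b$ on it. Thus $e$ is classical, and $C(e)$ is the cone of the Peirce space, which is an open face \cite[Chap.~IV]{FK94}. This proves the claim.

It follows that $C^*(M)$ is a face of $C^*(N)$, and that $\Sigma(M)$ consists of the cones of $\Sigma(N)$ lying in it. If cones of $\Sigma(N)$ and $\Sigma(N')$ share an interior point, they share a rational one $M$. Both then belong to $\Sigma(M)$, so they coincide. Stability under $G_\Z$ holds because the construction involves no choices.
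\end{proof}

The next proof uses barycentric subdivision in the way familiar from equivariant toroidal resolution.

\begin{prop}\label{propsub}
Given finitely many Euclidean cones, there is a $G_\Z$-stable subdivision of $\perf$ in which each of them is a finite union of cones.
\end{prop}

\begin{proof}
Let $\sigma$ be one of the cones, with $N$ as in the definition. Then $\sigma_j\subset U(N_j)$ for all $j$. Points of $\sigma_j^\circ$ have the weight filtration of $N_j$, so they are invertible in $U(N_j)$. By connectedness $\sigma_j^\circ\subset C(N_j)$. By \textbf{Theorem \ref{thmAMRT}}, finitely many cones of $\perf$ cover $\sigma$.

For $0\neq\tau\in\perf$, let $\beta(\tau)$ be the sum of its primitive generators in $\bigoplus L_j$. The barycentric subdivision $\Sigma^b$ has a simplicial cone spanned by $\beta(\tau_1),\dots,\beta(\tau_k)$ for each flag $\tau_1<\dots<\tau_k$. With $d=\dim\g$, define
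\[
\pi:|\Sigma^b|\to\R^d_{\geq0}
\]
by sending $\beta(\tau)$ to the standard basis vector numbered $\dim\tau$ and extending linearly on each cone. This map is $G_\Z$-invariant, and it is injective on each cone.

The sets $\pi(\sigma\cap\rho)$, for $\rho\in\Sigma^b$ and $\sigma$ in our list, are finitely many rational polyhedral cones. Choose a finite rational subdivision $\Xi$ of $\R^d_{\geq0}$ in which each is a union of cones. The cones $\rho\cap\pi^{-1}(\xi)$, with $\rho\in\Sigma^b$ and $\xi\in\Xi$, form the required subdivision.
\end{proof}

\begin{theorem}\label{thmA}
For any compactification $\bar B$, the following are equivalent.
\begin{description}
\item[(a).] On some finite \'etale cover of $B$, the period map has a $\Gamma$-fan for some arithmetic $\Gamma$.
\item[(b).] Each monodromy cone $\sigma$ has a rational interior point $N$ such that a finite-index subgroup of $Z_{G_\Z}(N)$ fixes $\sigma$ pointwise.
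\item[(c).] Each monodromy cone is Euclidean.
\item[(d).] For every $\Gamma$ with $\Gamma_0\leq\Gamma\leq G_\Z$, some subdivision of $\perf$ contains a $\Gamma$-fan for $\varphi$.
\end{description}
\end{theorem}

\begin{proof}
Assume (a), with fan $\Sigma$. By \textbf{Lemma \ref{lemcover}(i)}, $\sigma$ is covered by the relative interiors of finitely many cones of $\Sigma$. For one of them, say $\tau$, the set $\tau^\circ\cap\sigma^\circ$ has the dimension of $\sigma$. So $\sigma_\Q\subset\tau_\Q$, and we can choose a rational $N\in\tau^\circ\cap\sigma^\circ$. For $\gamma\in Z_\Gamma(N)$, the cones $\tau$ and $\Ad(\gamma)\tau$ share the interior point $N$ and hence are equal. Thus $Z_\Gamma(N)$ permutes the primitive generators of $\tau$, and a finite-index subgroup fixes them all. This gives (b).

\textbf{Theorem \ref{thmcent}} gives (b)$\Rightarrow$(c). \textbf{Proposition \ref{propsub}}, applied to representatives of the $\Gamma_0$-orbits of monodromy cones, and \textbf{Lemma \ref{lemcover}(ii)} give (c)$\Rightarrow$(d). Finally (d)$\Rightarrow$(a) on taking $\Gamma=G_\Z$.
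\end{proof}

For Calabi--Yau threefolds we use the types I--IV of \cite[Example~5.8]{KPR19}. Type I means that $N^2=0$ and the image of $N$ has pure Hodge type $(1,1)$.

\begin{corollary}\label{corCY}
Let $\varphi$ have Hodge numbers $(1,m,m,1)$, and let $\Gamma\geq\Gamma_0$ be arithmetic in $G=Sp(H,Q)$. A $\Gamma$-fan exists if and only if all monodromy cones of dimension at least two are of type $\mathrm{I}$.
\end{corollary}

\begin{proof}
Here $\g=\Sym^2H$ is absolutely simple. If $N^2\neq0$, then $\g$ has a weight $\geq4$, so $N$ is not classical. If $N^2=0$, then $J=\Sym^2L$, where $L=\operatorname{im}N$ is a Hodge structure of weight two. We have $J^-=0$ exactly when $L$ has only type $(1,1)$, or only types $(2,0)$ and $(0,2)$. In the latter case $\g^{-1,-1}$ is a line, so the cone is a ray.
\end{proof}

\section{Hodge--Tate degenerations}\label{S6}

A limit $(\sigma,F^\bullet)$ is \textbf{Hodge--Tate} if its mixed Hodge structure on $H$ has only types $(p,p)$. The function $q$ in the next proof is of the kind built from extension data by Green, Griffiths and Robles \cite{GGR21}.

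\begin{lemma}\label{lemHT}
If $\varphi$ has rank at least two and has a Hodge--Tate limit, then it has a Hodge--Tate monodromy cone of dimension at least two.
\end{lemma}

\begin{proof}
Hodge--Tate cones are nonzero, since $\varphi$ is not constant. Suppose they are all rays. By \eqref{eqpull} this persists on a finite cover, so we may assume $\Gamma_0$ neat.

Let $Z\subset\bar B$ be the set of points with Hodge--Tate limit. If a boundary component $Z_i$ with $N_i\neq0$ meets $Z$ at $x$, then $N_i$ spans the cone at $x$. The weight filtration is then constant along $Z_i$ near $x$, so the general point of $Z_i$ lies in $Z$. The graded variation along $Z_i$ is of Tate type and has finite monodromy. Hence, at any point of $Z_i$, the other logarithms act trivially on $\Gr^{W(N_i)}H$. The weight filtration there is the relative one \cite[Thm.~3.3]{CK82}, so it equals $W(N_i)$, and $Z_i\subset Z$. Thus $Z$ is a union of boundary components, and any other component meeting it has trivial monodromy.

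Replace $Z$ by a connected component, and let $\mathcal U$ be a small connected neighborhood of it. The variation extends to $\mathcal U\setminus Z$. Its monodromy group $\Delta$ there preserves the common ray, so it fixes a rational generator $N$. It therefore preserves the polarizations of the primitive parts of $\Gr^WH$, which are definite. By neatness, $\Delta$ acts trivially on $\Gr^WH$.

The filtrations opposite to $W_{2\bullet}$ form a principal homogeneous space under $\exp W_{-2}End(H_\CC)$, and the limit filtrations along $Z$ are among them. By the nilpotent orbit theorem, after shrinking $\mathcal U$ the lifted period map is $\exp(X)F_1^\bullet$, with $F_1^\bullet$ fixed and $X$ holomorphic with values in $W_{-2}End(H_\CC)$. Continuation by $\delta\in\Delta$ changes the class $\bar X\in\Gr^W_{-2}End(H_\CC)$ by the integral class of $\delta-1$. Choose an integral linear form $\ell$ on this space with $\ell(N)>0$, and set
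\[
q=\exp(2\pi i\,\ell(\bar X)).
\]
In local coordinates $t_i$ along $Z$, the function $q$ is a unit times $\prod t_i^{\ell(N_i)}$. So it is holomorphic on $\mathcal U$, with zero set $Z$.

As $Z$ is compact, the fibers of $q$ in a smaller neighborhood of $Z$ are compact, hence projective. On a resolution of a component of a nonzero fiber, the monodromy is unipotent and semisimple, hence trivial. By the theorem of the fixed part, $\varphi$ is constant on that component. So $\varphi$ has rank at most one, a contradiction.
\end{proof}

\begin{theorem}\label{thmB}
Let $\g$ be absolutely simple and $\Gamma\geq\Gamma_0$ arithmetic. Suppose $\varphi$ has rank at least two and has a Hodge--Tate limit. Then $\varphi$ has a $\Gamma$-fan if and only if $F^{-1}\g_\CC=\g_\CC$, that is, $D$ is classical.
\end{theorem}

\begin{proof}
Suppose a fan exists, and take the cone of \textbf{Lemma \ref{lemHT}}. By \textbf{Theorem \ref{thmA}} it has a classical interior point. Its bigrading has only types $(p,p)$, and $|2p|\leq2$ by \textbf{Lemma \ref{lemclassical}}. Hence $F^{-1}\g_\CC=\g_\CC$.

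Conversely, if $F^{-1}\g_\CC=\g_\CC$, then every limit has $|p|,|q|\leq1$. The weights lie in $[-2,2]$ and $\g(-2)$ has type $(-1,-1)$. So interior points of monodromy cones are classical, and \textbf{Theorem \ref{thmA}} applies.
\end{proof}

\begin{corollary}
Consider the family of all smooth hypersurfaces of dimension $n\geq2$ and degree $d\geq3$. Its period map has a fan for its monodromy group on some finite \'etale cover if and only if
\[
(n,d)\in\{(2,3),\,(2,4),\,(3,3),\,(3,4),\,(4,3),\,(5,3)\}.
\]
\end{corollary}

\begin{proof}
Cubic surfaces have constant period map. In the other cases the monodromy has finite index in the isometry group of primitive cohomology \cite{Bea86}, whose Lie algebra is absolutely simple, and the rank is at least two by infinitesimal Torelli. A degeneration to a smooth tropical hypersurface is Hodge--Tate \cite{IKMZ19}. So \textbf{Theorem \ref{thmB}} applies. The domain is classical exactly when the primitive cohomology has level one or is of K3 type, which gives the list.
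\end{proof}

\section{Period maps of type $(1,2,2,1)$}\label{S7}

In this section $H$ has Hodge numbers $(1,2,2,1)$ and $G=Sp(H,Q)$.

\begin{theorem}\label{thmC}
Let $\Gamma$ be Zariski dense in $G$, with $\Gamma_0\leq\Gamma\leq G_\Z$. Then $\varphi$ has a $\Gamma$-fan if and only if $\Gamma$ has infinite index in $G_\Z$, or all monodromy cones of dimension at least two are of type $\mathrm{I}$.
\end{theorem}

Identify $\g$ with $\Sym^2H_\Q$, letting $vv'$ act by $x\mapsto\frac12(Q(v,x)v'+Q(v',x)v)$. Then $[X,vv']=(Xv)v'+v(Xv')$. Let $\fl(\Gamma)$ be the set of nilpotent $X\in\g$ with $\exp(kX)\in\Gamma$ for some $k\geq1$. A Zariski dense subgroup of the integral points of a unipotent group has finite index. So $\fl(\Gamma)$ meets the Lie algebra of any unipotent $\Q$-subgroup in a $\Q$-subalgebra.

We need the criterion of Singh and Venkataramana.

\begin{theorem}[{\cite[Thm.~1.2]{SV14}}]\label{thmSV}
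Let $\Gamma\leq G_\Z$ be Zariski dense and contain transvections along vectors $w_1,w_2,w_3$ which span a three-dimensional space $V$ with $Q|_V\neq0$. If the group generated by their restrictions to $V$ contains a nontrivial element of the unipotent radical of $Sp(V,Q|_V)$, then $\Gamma$ is arithmetic.
\end{theorem}

The first case in the proof of the next lemma also appears in \cite{BDN22}.

\begin{lemma}\label{lemarith}
Let $\Gamma\leq G_\Z$ be Zariski dense and $P\subset H_\Q$ an isotropic plane. If $\fl(\Gamma)\cap\Sym^2P$ has dimension at least two and contains a nonzero square $v^2$, then $\Gamma$ is arithmetic.
\end{lemma}

\begin{proof}
Completing the square, we find a basis $v,v'$ of $P$ with $v'^2\in\fl(\Gamma)$ or $vv'\in\fl(\Gamma)$.

Suppose $v'^2\in\fl(\Gamma)$. By density some $w\in\Gamma v$ pairs nontrivially with both $v$ and $v'$. Rescale $v'$ so that $Q(v',w)=Q(v,w)$. The radical of $V=\langle v,v',w\rangle$ is spanned by $v'-v$. The element $\exp(kv'^2)\exp(-kv^2)$ fixes $v$ and $v'$, and it adds $kQ(v,w)(v'-v)$ to $w$. So \textbf{Theorem \ref{thmSV}} applies.

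Suppose $vv'\in\fl(\Gamma)$. Choose $w\in\Gamma v$ with $Q(v,w)\neq0$, and add a multiple of $v$ to $v'$ so that $Q(v',w)=0$. For suitable $k$, the vector $w'=\exp(kvv')w=w+\frac k2Q(v,w)v'$ lies in $\Gamma v$. It is orthogonal to $w$ and independent of it, so the first case applies to $\langle w,w'\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

By \textbf{Corollary \ref{corCY}} it remains to construct a fan when $\Gamma$ has infinite index, which we now assume. Let $\mathcal S$ be the set of $\Gamma$-translates of monodromy cones.

The nontrivial limits have types $\mathrm I_1,\mathrm I_2,\mathrm{II}_0,\mathrm{II}_1,\mathrm{III}_0,\mathrm{IV}_1,\mathrm{IV}_2$ \cite[Example~5.8]{KPR19}. Their Jordan types are, in this order,
\[
(2,1^4),\quad(2^2,1^2),\quad(2^2,1^2),\quad(2^3),\quad(3^2),\quad(4,1^2),\quad(4,2).
\]
The sign of $Q(\cdot,N\cdot)$ separates $\mathrm I_2$ from $\mathrm{II}_0$, so the type of a cone is determined by any interior point. Cones of type $\mathrm{II}_0$ are rays, as seen above. So are those of types $\mathrm{III}_0$ and $\mathrm{IV}_1$, because $V_2$ then occurs once in $\Sym^2H$ and $\dim J=1$. Apart from type I, a cone $\sigma\in\mathcal S$ which is not a ray therefore falls under one of two cases:
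\begin{description}
\item[Case 1.] $\sigma$ has type $\mathrm{II}_1$;
\item[Case 2.] $\sigma$ has type $\mathrm{IV}_2$.
\end{description}
Let $\mathcal R$ be the $\Gamma$-stable set of rays whose interior has the form $\sigma'^\circ\cap\sigma''^\circ$ with $\sigma',\sigma''\in\mathcal S$. It includes all rays in $\mathcal S$. We show that in both cases $\dim\sigma=2$, and only finitely many rays of $\mathcal R$ meet $\sigma^\circ$. Fix a rational $N\in\sigma^\circ$.

\subsubsection{Analysis of case 1}

The isotropic space $L=\operatorname{im}N$ has Hodge numbers $(1,1,1)$. Let $v$ span $L^{1,1}$ and $\omega$ span $L^{2,0}$. Then $\g^{-1,-1}=\langle v^2,\omega\bar\omega\rangle$, so this plane equals $\sigma_\CC$. It contains exactly one line of elements of rank one and exactly one of rank two. Both lines are therefore rational, and we may take $v$ rational. Then $v^2\in\fl(\Gamma)$.

Let $\sigma'\in\mathcal S$ be two-dimensional and share an interior point $N'$ with $\sigma$. Then $\sigma'$ is spanned linearly by $N'$ and a square $v'^2\in\fl(\Gamma)$ with $v'\in L$. By \textbf{Lemma \ref{lemarith}}, $v'$ is proportional to $v$. So $\sigma$ and $\sigma'$ span the same plane. It follows that every ray of $\mathcal R$ meeting $\sigma^\circ$ belongs to $\mathcal S$.

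In integral bases, the determinant of $M:H/L^\perp\to L$ restricts to $\sigma_\Q$ as $xy^2$, for independent rational linear forms $x$ and $y$. The rays of $\mathcal S$ form finitely many $\Gamma$-orbits. So on the primitive generators of those meeting $\sigma^\circ$, the form $xy^2$ takes finitely many values, all nonzero. Each nonzero value is taken at only finitely many lattice points, which proves the claim.

\subsubsection{Analysis of case 2}

Now $W_0=\langle\alpha\rangle$ is a line, $W_2$ is Lagrangian, and $W_4=\alpha^\perp$. We have
\[
W_{-2}\g=\alpha W_4+\Sym^2W_2,\qquad W_{-4}\g=\alpha W_2,\qquad W_{-6}\g=\Q\alpha^2.
\]
For $X\in W_{-2}\g$, let $t(X):\Gr_2^WH\to W_0$ be the induced map. The kernel of $t$ is $\Sym^2W_2$. Let $P$ be the isotropic plane $\ker(N|_{W_2})$, which contains $\alpha$.

On $\Sym^2\Gr_2^WH$, the bracket with $N$ is contraction with $t(N)$. It maps onto $\Gr^W_{-4}\g$, and its kernel is the line $\Sym^2(P/W_0)$. This has two consequences.

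\begin{description}
\item[(A).] A nonzero $M\in\sigma_\Q$ with $t(M)=0$ is a multiple of $u^2$ for some $u\in P\setminus W_0$. Indeed, in the Deligne splitting $M$ lies in $\Sym^2H^{1,1}$ and commutes with $N$.
\item[(B).] A subspace of $\Gr^W_{-2}\g$ which contains $N$ and is abelian in $\Gr^W\g$ has dimension at most two. Indeed, the centralizer of $N$ in $\Gr^W_{-2}\g$ has dimension $5-2=3$ and meets $\ker t$ in $\Sym^2(P/W_0)$. So $t$ is surjective on it, and it contains an element not commuting with that line.
\end{description}
In particular $\dim\sigma=2$. Put $\fn=\fl(\Gamma)\cap W_{-2}\g$. We claim that
\begin{equation}\label{eqn}
\fn\subset\sigma_\Q+\Q\alpha^2.
\end{equation}
Suppose $\alpha v\in\fn$ with $v\in W_2\setminus W_0$. If $Xv\neq0$ for some $X\in\fn$, then $\alpha^2\in\fn$, and \textbf{Lemma \ref{lemarith}} makes $\Gamma$ arithmetic. Otherwise $v\in P$ and $t(\fn)$ is a line. By (A), $\fn$ then contains $u^2$ with $u\in P\setminus W_0$, and the lemma again makes $\Gamma$ arithmetic. Hence $\fn\cap W_{-4}\g\subset\Q\alpha^2$. The image $\Pi$ of $\fn$ in $\Gr^W_{-2}\g$ is therefore abelian, and by (B) it is the image of $\sigma_\Q$. This proves \eqref{eqn}. In particular $\fn$ is abelian.

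The stabilizer $\Gamma_W$ of $W_\bullet$ in $\Gamma$ acts on the plane $\Pi$. It preserves a lattice and, up to sign, the nonzero binary quintic
\[
h(M)=\det(M^3:\Gr^W_6\to\Gr^W_0)\cdot\det(M:\Gr^W_4\to\Gr^W_2).
\]
We check that $h$ has at least two distinct roots. This is clear unless the first factor has a triple root, spanned by some $M\in\sigma_\Q$. In that case $N^2M=NM^2=0$ on $\Gr^W_6$. So $M\Gr_6^W$ is primitive and isotropic for $Q(\cdot,N\cdot)$, hence zero. By duality $t(M)=0$, and $M=cu^2$ by (A). The second factor at $N+sM$ is a nonzero constant times $1+sc\,Q(u,N^{-1}u)$. Here $N^{-1}u\in\Gr^W_4$ is primitive, so $Q(u,N^{-1}u)\neq0$. This gives a second root.

An element of infinite order in $GL_2(\Z)$ preserving $\pm h$ would have a power fixing $h$ and all its roots. That power cannot be unipotent, as there are two roots. It cannot be hyperbolic, as there would then be exactly two roots, of equal multiplicity, while $\deg h=5$. So $\Gamma_W$ has finite image in $GL(\Pi)$.

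The kernel fixes the class of $N$ and hence preserves the definite primitive forms, so it acts on $\Gr^WH$ through a finite group. The elements acting trivially on $\Gr^WH$ lie in $\exp\fn$ and centralize $\fn$. Thus $\Gamma_W$ acts on $\fn$ through a finite group. The cones of $\mathcal S$ with weight filtration $W_\bullet$ lie in $\fn_\R$ and form finitely many $\Gamma_W$-orbits, so there are finitely many of them. This proves the claim.

\subsubsection{Construction of the fan}

Cones of type I are Euclidean, and their nonzero faces have type I. By \textbf{Proposition \ref{propsub}}, the union of the type I members of $\mathcal S$ and $\{0\}$ is the support of a $\Gamma$-stable fan $\Sigma_{\mathrm I}$ in which each of them is a finite union of cones. Cut every cone in Cases 1 and 2 along the finitely many rays of $\mathcal R$ inside it. Let $\Sigma$ consist of the resulting pieces, the rays of $\mathcal R$ not of type I, and $\Sigma_{\mathrm I}$.

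The set $\Sigma$ is $\Gamma$-stable and closed under taking faces. Cones of different types have disjoint interiors, and no ray of $\mathcal R$ meets the interior of a piece. Suppose two pieces share an interior point. They are coplanar, since otherwise that point would lie on a ray of $\mathcal R$. Neither has an edge of the other in its interior, so they coincide. Hence $\Sigma$ is a fan, and \textbf{Lemma \ref{lemcover}(ii)} completes the proof. \qed

\section{Appendix: Two examples}

\subsection{The Hosono--Takagi family}

We use the basis $\alpha_0,\alpha_1,\alpha_2,\beta_2,\beta_1,\beta_0$ and the monodromy logarithms $N_x$, $N_y$, $N_{E_1}$, $N_{p_1,1}$ of \cite{HT14,HT18}, as recorded in \cite[\S5]{Den21}. The monodromy cone $\sigma=\R_{\geq0}\langle N_x,N_y\rangle$ is two-dimensional of type $\mathrm{IV}_2$. By \textbf{Corollary \ref{corCY}} and \textbf{Theorem \ref{thmA}}, there is no fan for any arithmetic group, on any finite \'etale cover.

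The obstruction can be written down. We have
\[
N_x\alpha_1=N_y\alpha_2=-\alpha_0,\qquad N_x\alpha_2=N_y\alpha_1=N_x\alpha_0=N_y\alpha_0=0.
\]
For positive integers $s,t$, put $\gamma=\exp\big(k\,\alpha_0(t\alpha_1-s\alpha_2)\big)$. This lies in any given arithmetic group for a suitable $k\geq1$, and
\begin{equation}
\Ad(\gamma)(s'N_x+t'N_y)=s'N_x+t'N_y+k(s't-st')\alpha_0^2.
\end{equation}
So $\sigma\cap\Ad(\gamma)\sigma$ is exactly the ray through $sN_x+tN_y$, and every rational interior ray arises in this way. The argument of \cite[\S6.2]{Den21} compares the images of cones in $\Gr^W_{-2}\g$, where these elements $\gamma$ act trivially.

Nor does it help to use the monodromy group $\Gamma_0$ itself, for it is arithmetic. The common kernel of $N_x$ and $N_y$ is $\langle\alpha_0\rangle$, and their images span $\alpha_0^\perp$. A nonzero subspace of $H_\CC$ stable under the monodromy logarithms therefore contains $\alpha_0$. It then contains $N_{p_1,1}\alpha_0$, which has $\beta_0$-coordinate $1$ and so generates $H_\CC$ under $N_x$ and $N_y$. Thus the Lie algebra of the Zariski closure of $\Gamma_0$ acts irreducibly. It contains $N_{E_1}$, a nonzero multiple of $\alpha_1^2$. An irreducible subalgebra of $\mathfrak{sp}_6$ containing a nilpotent of rank one is all of $\mathfrak{sp}_6$ \cite[Thm.~1.5]{Kat90}, so $\Gamma_0$ is Zariski dense. Finally, $\fl(\Gamma_0)\cap W_{-2}\g$ contains $\alpha_1^2$ and $[N_x,\alpha_1^2]=-2\alpha_0\alpha_1$. By \textbf{Lemma \ref{lemarith}}, $\Gamma_0$ has finite index in $Sp(6,\Z)$.

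\subsection{Non-classical cones which fit into a fan}

Let $K$ be a totally real field of degree $r$, and let $B$ be a Hilbert modular variety for $K$ at neat level. Let $\mathbb V$ be the first cohomology of the universal abelian variety, which has rank two over $K$. Regard $\Sym^3_K\mathbb V$ as a variation with group $G=\operatorname{Res}_{K/\Q}Sp_4$. Then $D$ is a product of $r$ domains of type $(1,1,1,1)$.

On a smooth toroidal compactification, the maximal monodromy cones have dimension $r$ and lie in $(K\otimes\R)N$. The element $N$ is principal nilpotent in every real factor, so it is not classical. The cones are nevertheless Euclidean, and a $G_\Z$-fan exists. Thus the field $K_j$ cannot be replaced by $\Q$ in Main Result 1, and absolute simplicity cannot be weakened to $\Q$-simplicity in Main Result 2.

\begin{thebibliography}{AMRT10}

\bibitem[And92]{And92} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

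\bibitem[AMRT10]{AMRT10} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[BDN22]{BDN22} J. Bajpai, D. Dona and M. Nitsche, \emph{Arithmetic monodromy in $Sp(2n)$}, arXiv:2209.07402.

\bibitem[BFMT25]{BFMT25} B. Bakker, S. Filipazzi, M. Mauri and J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[Bea86]{Bea86} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[Bor66]{Bor66} A. Borel, \emph{Density and maximality of arithmetic subgroups}, J. Reine Angew. Math. 224 (1966).

\bibitem[CK82]{CK82} E. Cattani and A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).

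\bibitem[CKS86]{CKS86} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

\bibitem[Che23]{Che23} C. Chen, \emph{Completion of a period map of Hodge type $(1,2,2,1)$}, arXiv:2311.10212.

\bibitem[Den21]{Den21} H. Deng, \emph{Extension of period maps by polyhedral fans}, arXiv:2110.07080, October 2021.

\bibitem[Den23]{Den23} H. Deng, \emph{Space of nilpotent orbits and extension of period maps (I): the weight 3 Calabi--Yau types}, arXiv:2306.11254.

\bibitem[DR23]{DR23} H. Deng and C. Robles, \emph{Completion of two-parameter period maps by nilpotent orbits}, arXiv:2312.00542.

\bibitem[DT25]{DT25} H. Deng and J. Tsimerman, \emph{On the generalized toroidal completion of period mappings}, arXiv:2506.10109.

\bibitem[FK94]{FK94} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford Univ. Press, 1994.

\bibitem[GGR21]{GGR21} M. Green, P. Griffiths and C. Robles, \emph{Natural line bundles on completions of period mappings}, arXiv:2102.06310.

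\bibitem[Hay13]{Hay13} T. Hayama, \emph{Kato--Usui partial compactifications over the toroidal compactifications of Siegel spaces}, arXiv:1301.2870.

\bibitem[HT14]{HT14} S. Hosono and H. Takagi, \emph{Determinantal quintics and mirror symmetry of Reye congruences}, Comm. Math. Phys. 329 (2014).

\bibitem[HT18]{HT18} S. Hosono and H. Takagi, \emph{Movable vs monodromy nilpotent cones of Calabi--Yau manifolds}, SIGMA 14 (2018).

\bibitem[IKMZ19]{IKMZ19} I. Itenberg, L. Katzarkov, G. Mikhalkin and I. Zharkov, \emph{Tropical homology}, Math. Ann. 374 (2019).

\bibitem[KNU13]{KNU13} K. Kato, C. Nakayama and S. Usui, \emph{Classifying spaces of degenerating mixed Hodge structures, III: spaces of nilpotent orbits}, J. Algebraic Geom. 22 (2013).

\bibitem[KU08]{KU08} K. Kato and S. Usui, \emph{Classifying spaces of degenerating polarized Hodge structures}, Ann. of Math. Studies 169, Princeton Univ. Press.

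\bibitem[Kat90]{Kat90} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton Univ. Press, 1990.

\bibitem[KKMS73]{KKMS73} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KP16]{KP16} M. Kerr and G. Pearlstein, \emph{Boundary components of Mumford--Tate domains}, Duke Math. J. 165 (2016).

\bibitem[KPR19]{KPR19} M. Kerr, G. Pearlstein and C. Robles, \emph{Polarized relations on horizontal $SL(2)$'s}, Doc. Math. 24 (2019).

\bibitem[LS26]{LS26} K. Liu and Y. Shen, \emph{Projective completions of period maps by nilpotent orbits}, arXiv:2612.20476.

\bibitem[Loo14]{Loo14} E. Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compositio Math. 150 (2014).

\bibitem[LL97]{LL97} E. Looijenga and V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).

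\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[SV14]{SV14} S. Singh and T. N. Venkataramana, \emph{Arithmeticity of certain symplectic hypergeometric groups}, Duke Math. J. 163 (2014).

\bibitem[Tit62]{Tit62} J. Tits, \emph{Une classe d'alg\`ebres de Lie en relation avec les alg\`ebres de Jordan}, Indag. Math. 24 (1962).

\bibitem[Wat08]{Wat08} K. Watanabe, \emph{A counterexample to a conjecture of complete fan}, J. Math. Kyoto Univ. 48 (2008).

\end{thebibliography}

\end{document}
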